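\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{result}{Result}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{algo}{Algorithm}
\newtheorem{distribution}{Distribution}

\newcommand{\Ot}{\widetilde O}
\newcommand{\Omt}{\widetilde\Omega}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\En}{\mathcal E}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Viol}{\operatorname{Viol}}
\newcommand{\Hel}{\operatorname{Hel}^2}

\title{Two Passes Are Necessary and Sufficient\\ for Sketching Graph Spanners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A dynamic graph stream describes an $n$-vertex graph by a sequence of edge insertions and deletions. Connectivity, cuts and spectra of such a graph can be recovered in one pass from a linear sketch of $\Ot(n)$ bits. How many passes it takes to recover good approximations of its \emph{distances} has been open since these sketches were introduced. We show that for linear sketches the answer is two.
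\begin{itemize}
\item For every $k\ge 2$, a $(3k-1)$-spanner can be computed in \emph{two passes} and $\Ot(n^{1+1/k})$ space. In $\Ot(n)$ space this gives stretch $O(\log n/\log\log n)$, which is optimal up to a constant for any number of passes. The two-pass algorithms known before have stretch $2^{\Theta(k)}$.
\item In \emph{one pass}, any linear sketch that yields a $t$-spanner, or only a $t$-approximation of the distance between two fixed vertices, needs
\[
\Omega\bigl(n^{3/2}/t^{5/2}\bigr)\text{ bits over any abelian group,}\quad\text{and}\quad \Omega\bigl(n^2/t^3\bigr)\text{ bits over }\F_2,
\]
for all $t$ up to a small multiple of $n^{1/3}$. So sketches of size $\Ot(n)$ have polynomial stretch. To our knowledge, this is the first bound beyond the girth bound that covers all linear sketches of unweighted simple graphs.
\end{itemize}
Both proofs build on the sampling lemma of Assadi, Hoppenworth and Sundaresan for single-source shortest paths.
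\end{abstract}

\section{Introduction}

In a dynamic graph stream, the edges of an $n$-vertex graph $G$ are inserted and deleted in an arbitrary order. An algorithm reads the updates in a few passes, and its memory is much smaller than $G$. Ahn, Guha and McGregor~\cite{AGM12a} showed that \emph{linear sketches} are surprisingly powerful in this model, and they have been its basic tool ever since. We study the computation of \textbf{spanners}. A $t$-spanner of $G$ is a subgraph that preserves every distance up to the factor $t$, called the stretch.

Every graph has a $(2k-1)$-spanner with $O(n^{1+1/k})$ edges~\cite{ADDJS93}, and without deletions one pass is enough to find one (see~\cite{FKMSZ05}). With deletions, the problem goes back to~\cite{AGM12b}. Filtser, Kapralov and Nouri~\cite{FKN21} identified the following as an open problem:
\begin{quote}
\emph{What is the optimal trade-off between passes, stretch and space for spanners in dynamic streams?}
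\end{quote}

\paragraph{Upper bounds.} Fix the space to $\Ot(n^{1+1/k})$, where $\Ot$ hides polylogarithmic factors in $n$. Stretch $2k-1$ takes $k$ passes in~\cite{AGM12b} and $\lfloor k/2\rfloor+1$ passes in~\cite{FWY20}. With $O(\log k)$ passes the stretch is $O(k^{\log_2 3})$, and with $\operatorname{polylog}(k)$ passes it is $k^{1+o(1)}$~\cite{FKN21,BDGMN21}. With two passes it is $2^{\Theta(k)}$~\cite{KW14,FKN21}. For one pass, \cite{FKN21} obtain stretch $\Ot(n^{2/3})$ in space $\Ot(n)$, and more generally stretch $t$ in space $\Ot(n^2/t^{3/2})$. They conjecture that this is close to optimal.

\paragraph{Lower bounds.} Graphs of high girth force space $n^{1+\Omega(1/t)}$ for stretch $t$, whatever the number of passes. This bound does not use deletions. Chen, Khanna and Li~\cite{CKL22} confirmed the one-pass conjecture up to $n^{o(1)}$ factors under two restrictions: the edges carry real weights within a constant factor of each other, and each measurement involves only the edges at one vertex.

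\medskip\noindent
For space $\Ot(n)$, the best bounds we are aware of thus leave the following picture:
\begin{itemize}
\item two passes give stretch $2^{O(\log n/\log\log n)}$, and
\item nothing excludes a one-pass linear sketch of stretch $O(\log n/\log\log n)$.
\end{itemize}

\subsection{Our Contributions}

Our first result improves the stretch of two-pass algorithms exponentially.

\begin{result}\label{res:upper}
For every $k\ge2$, a randomized algorithm computes a $(3k-1)$-spanner of a dynamic stream in two passes and $\Ot(n^{1+1/k})$ space. With $p\le\log n$ passes and the same space, the stretch is at most $(2+2/p)k+5$.
\end{result}

Under the Erd\H{o}s girth conjecture, $2k-1$ is the best stretch for this space when $k$ is constant. Two passes thus come within a factor $3/2$ of the optimum, and a constant number of passes brings the leading constant arbitrarily close to $2$. Taking $k=\Theta(\log n/\log\log n)$ gives space $\Ot(n)$ and stretch $O(\log n/\log\log n)$, which matches the girth bound.

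Our second result shows that the second pass cannot be removed.

\begin{result}\label{res:lower}
Let $t\le cn^{1/3}$ for a small constant $c>0$. A randomized linear sketch of unweighted simple graphs that yields a $t$-spanner, or a $t$-approximation of the distance between two fixed vertices, has size $\Omega(n^{3/2}/t^{5/2})$. If the sketch is over $\F_2$, it has size $\Omega(n^2/t^3)$.
\end{result}

The first bound allows any abelian group, and so it covers integer and modular measurements of any shape. For size $\Ot(n)$, the two bounds give stretch $\Omt(n^{1/5})$ and $\Omt(n^{1/3})$. This confirms the prediction of~\cite{FKN21} that one-pass sketches have polynomial stretch. The second bound also holds for \emph{all} one-pass algorithms, linear or not, when updates toggle edges (Appendix~\ref{app:ext}).

We point out what we do not prove. We do not reach the conjectured exponent $2/3$, nor stretch exactly $2k-1$ in two passes. We also prove no lower bound for non-linear algorithms on streams that label each update as an insertion or a deletion and keep the graph simple throughout. The known reductions from streaming algorithms to sketches~\cite{LNW14,AHLW16} need long streams with large intermediate multiplicities, and we do not use them.

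\subsection{Our Techniques}

Assadi, Hoppenworth and Sundaresan~\cite{AHS25} approximate single-source shortest paths by solving the problem on a sample and then concentrating on the edges that violate the triangle inequality. Their key step is a \emph{sampling lemma}. There are few candidate solutions, and a candidate that many edges violate is unlikely to be consistent with the sample. By a union bound, few edges violate the solution that is actually found. The argument descends from~\cite{Cla95,KKT95,Ass24}. We use it in both directions.

\paragraph{Upper bounds.} The candidates are sparse graphs on a small set of cluster centers. There are so few of them that one round of sampling leaves only $\Ot(n^{1+1/k})$ violating edges. The second pass collects them all.

\paragraph{Lower bounds.} The candidates are the linear tests that a decoder can apply to the sketch, and the sample is a random half of a set of vertices. The sampling lemma says that every test behaves almost identically on the two halves. Applying it along a chain of layers shows that no test separates a long edge from the short ones.

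\section{Technical Overview}

This section is informal and ignores logarithmic factors. The proofs do not depend on it.

\subsection{Upper Bound}

Suppose that $G$ is $d$-regular and that we can store $D=n^{1/k}$ edges per vertex. We then sample edges at rate $D/d$. If the candidate solutions have $\gamma$ edges, the sampling lemma leaves $\gamma d/D$ violating edges. Spanners of $G$ have $\gamma\ge n$, so this number grows with $d$.

However, a random set of $n/d$ vertices dominates $G$, and we can contract every vertex into a neighbor from this set. The contracted graph has spanners of stretch about $k$ with $\gamma=(n/d)D^2$ edges. Now $d$ cancels and $nD$ violating edges remain. Undoing the contraction triples the stretch. Finally, the sample does not depend on the contraction, so both are obtained in the same pass.

\paragraph{Comparison with prior work.} Discarding the edges spanned by a sample already appears in~\cite{FKN21}. Contracting stars separately for each degree class is due to Dory, Fischer, Khoury and Leitersdorf~\cite{DFKL21}. Fischer, Horowitz and Oshman~\cite{FHO22} combined it with subsampling to obtain stretch $6k-1$ in $O(1)$ rounds of a parallel model. Theirs is the closest earlier algorithm, and we expect that it can be adapted to some constant number of passes. What is new in Result~\ref{res:upper} is that two passes suffice, and that the stretch lies between $2k$ and $3k$.

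\subsection{Lower Bound}

As in~\cite{FKN21,CKL22}, the hard graph is a long thick path with one planted edge between its ends. It has random layers $X_0,Y_0,\dots,X_t,Y_t$ of size about $n/t$. The set $U$ contains all pairs between consecutive layers, and the input is a random half of $U$, possibly with an edge from $u\in X_0$ to $v\in Y_t$.

Consider first a sketch of $s$ bits over $\F_2$. The decoder can detect $uv$ only if some linear test vanishes on $U$ but not on $uv$. Fix such a test and let $e_i$ count the pairs between $u$ and $Y_i$ on which it is nonzero. Then $e_0=0$.

To compare $e_{i-1}$ with $e_i$, let $Y=Y_{i-1}\cup Y_i$. The star from $u$ to $Y$ looks like the star from any vertex of $X_i$ to $Y$, and about $n$ such stars share the total rank $s$. So modulo a suitable \emph{background} $B\subseteq U$, the star of $u$ has rank about $s/n$. Tests that vanish on $B$ therefore show only $2^{O(s/n)}$ patterns on this star. We can choose $B$ without knowing how $Y$ splits into $Y_{i-1}$ and $Y_i$, and this split is random. A union bound over the patterns gives $\sqrt{e_i}\le\sqrt{e_{i-1}}+O(\sqrt{s/n})$. Hence $e_t=O(t^2s/n)$, which is a small fraction of $|Y_t|$ when $s\ll n^2/t^3$.

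Over a general group the tests are characters. The relevant characters are only close to trivial on $U$, so a large background has a cost. Balancing this cost against the rank gives the weaker exponent. We also replace the union bound by an integral over all characters.

\paragraph{Comparison with \cite{CKL22}.} That work hides the planted edge under real-valued weights and analyzes measurements that are local to a vertex. We assume nothing about the measurements and use $0/1$ inputs, at the price of a smaller exponent.

\section{Preliminaries}

\paragraph{Notation.} Graphs are simple, undirected and unweighted, and we identify a graph with its edge set. Space is measured in bits. We assume that $n$ is large. ``With high probability'' means with probability $1-O(1/n)$.

\subsection*{Graph and Streaming Primitives}

\begin{fact}[\cite{ADDJS93}]\label{fact:greedy}
For every integer $\ell\ge1$, each graph on $z$ vertices has a $(2\ell-1)$-spanner with at most $2z^{1+1/\ell}$ edges.
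\end{fact}

\begin{proposition}[see \cite{JST11}]\label{prop:prim}
Let $W$ be the set of edges of $G$ that lie in a set of pairs fixed before a pass. There are linear sketches, computed during that pass, that
\begin{enumerate}
\item[(i)] return a uniform element of $W$, or report that $W$ is empty, with total variation error $n^{-10}$, using $\operatorname{polylog}(n)$ bits;
\item[(ii)] return all of $W$ provided that $|W|\le K$, using $\Ot(K)$ bits.
\end{enumerate}
\end{proposition}

\subsection*{Linear Sketches}

\begin{definition}
A \textbf{linear sketch} consists of an abelian group $A$ and an element $a_f\in A$ for every pair $f$ of vertices. The sketch of $G$ is $\Phi(G)=\sum_{f\in G}a_f$. It has \textbf{size} $s$ if $\Phi$ takes at most $2^s$ values on simple graphs. It is \textbf{over} $\F_2$ if $A$ is a vector space over $\F_2$. A randomized sketch is a distribution over sketches of size $s$. Its decoder sees the random choices and has unlimited resources.
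\end{definition}

We may assume that the $a_f$ generate $A$. Let $\Theta$ be the compact group of characters of $A$, with Haar probability measure $d\theta$. We write $\theta_f=\theta(a_f)$, which is a complex number of modulus one. For a finitely supported function $\psi$ on $A$, put $\widehat\psi(\theta)=\sum_a\psi(a)\theta(a)$. Plancherel's identity states that $\sum_a|\psi(a)|^2=\int|\widehat\psi|^2\,d\theta$.

For distributions $p,q$, let $\Hel(p,q)=\sum_x(\sqrt{p(x)}-\sqrt{q(x)})^2$. We use three standard facts: $\Hel$ is jointly convex, it is at most the KL divergence $D(p\|q)$, and the total variation distance is at most $\sqrt{\Hel(p,q)}$. Entropy and information are measured in nats.

\section{The Upper Bound}

The next theorem is the formal version of Result~\ref{res:upper}.

\begin{theorem}\label{thm:upper}
Let $2\le k,p\le\log n$ be integers, and let
\[
\ell=\lfloor k/2\rfloor\ \text{ if }p=2,\qquad \ell=\Bigl\lceil\frac{(p+1)k}{3p}\Bigr\rceil\ \text{ if }p>2 .
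\]
There is a $p$-pass algorithm for dynamic streams that uses $\Ot(n^{1+1/k})$ space and, with high probability, outputs a $(6\ell-1)$-spanner.
\end{theorem}

Put $t=6\ell-1$ and $\lambda=\lceil16\,n^{1/k}\ln n\rceil$. For a subgraph $H\subseteq G$, its set of \textbf{violating} edges is
\[
\Viol(H)=\{uv\in G:\ \dist_H(u,v)>t\}.
\]
The subgraph $H\cup\Viol(H)$ is always a $t$-spanner. So our only task is to make $\Viol(H)$ small.

\begin{algo}\label{alg}\
\begin{enumerate}
\item For each $0\le j\le\log n$, form $Z_j$ by picking every vertex independently with probability $\min\{1,\,4\ln n/2^j\}$. Let $H$ consist of the following edges:
\begin{enumerate}
\item for each vertex $v$ and each $j$, one edge from $v$ to a neighbor $c_j(v)\in Z_j$, if there is such a neighbor;
\item for each non-isolated vertex $v$, a sample of $\lambda$ independent uniform edges at $v$.
\end{enumerate}
\item Repeat $p-2$ times: add to $H$ a sample of $n\lambda$ independent uniform edges of $\Viol(H)$, if this set is nonempty.
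\item Return $H\cup\Viol(H)$.
\end{enumerate}
\end{algo}

We analyze the algorithm with exact samples, and turn to its implementation afterwards. Note that at most $n^{2\gamma}$ graphs on the vertex set of $G$ have at most $\gamma$ edges.

\begin{lemma}[Sampling Lemma]\label{lem:first}
With high probability, after Step 1,
\[
|\Viol(H)|\le 2n\lambda+O\bigl(n^{1-1/k+(1-1/k)/\ell}\log^2n\bigr).
\]
\end{lemma}

\begin{proof}
Let the \emph{owner} of an edge be its endpoint of smaller degree, with ties broken arbitrarily. Let $E_j$ be the set of edges whose owner has degree in $[2^j,2^{j+1})$. The classes with $2^j<\lambda$ contain at most $2n\lambda$ edges in total.

Fix a class with $\lambda\le2^j\le n$, and put $z=16n\ln n/2^j\le n^{1-1/k}$. With probability $1-O(n^{-3})$, we have $|Z_j|\le z$ and every vertex of degree at least $2^j$ has a neighbor in $Z_j$. Condition on such an outcome of Step 1(a). Then $c=c_j$ is defined on both endpoints of each edge of $E_j$. The samples of Step 1(b) are independent of this conditioning.

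A \emph{candidate} is a graph $S$ on $Z_j$ with at most $\gamma=2z^{1+1/\ell}$ edges. Let
\[
B(S)=\{uv\in E_j:\ \dist_S(c(u),c(v))>2\ell-1\},\qquad b=\frac{3\gamma\ln n\cdot2^{j+1}}{\lambda}.
\]
Suppose that $|B(S)|>b$, and let $b_v$ be the number of edges of $B(S)$ owned by $v$. Step 1(b) misses $B(S)$ with probability at most
\[
\prod_v\Bigl(1-\frac{b_v}{2^{j+1}}\Bigr)^{\lambda}\le\exp\Bigl(-\frac{\lambda|B(S)|}{2^{j+1}}\Bigr)\le n^{-3\gamma}.
\]
There are at most $n^{2\gamma}$ candidates, and $\gamma\ge3$. So with probability $1-n^{-3}$, every candidate with $|B(S)|>b$ has a sampled edge in $B(S)$.

Now consider the graph on $Z_j$ that has the edge $c(x)c(y)$ for each sampled $xy\in E_j$ with $c(x)\ne c(y)$. Let $S^*$ be a $(2\ell-1)$-spanner of it given by Fact~\ref{fact:greedy}. Then $S^*$ is a candidate, and no sampled edge lies in $B(S^*)$. Therefore
\[
|B(S^*)|\le b=\frac{192\,n\ln^2n\cdot z^{1/\ell}}{\lambda}\le12\,n^{1-1/k+(1-1/k)/\ell}\ln n .
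\]
Each edge of $S^*$ corresponds to a walk $c(x),x,y,c(y)$ of length three in $H$. Hence every $uv\in E_j\setminus B(S^*)$ satisfies $\dist_H(u,v)\le1+3(2\ell-1)+1=t$. Summing over the $O(\log n)$ classes proves the lemma.
\end{proof}

The same argument, without the contraction, controls Step 2.

\begin{claim}\label{clm:later}
With probability $1-n^{-3}$, an iteration of Step 2 multiplies $|\Viol(H)|$ by at most $n^{1/(3\ell)-1/k}$.
\end{claim}

\begin{proof}
Let $W=\Viol(H)$ before the iteration, and let $\gamma=2n^{1+1/(3\ell)}$. For a graph $S$ with at most $\gamma$ edges, put $B(S)=\{uv\in W:\dist_S(u,v)>t\}$. If $|B(S)|>|W|\cdot3\gamma\ln n/(n\lambda)$, then the sample misses $B(S)$ with probability at most $n^{-3\gamma}$. So with probability $1-n^{-\gamma}$, the sample meets all such sets.

By Fact~\ref{fact:greedy}, the sample has a $t$-spanner $S^*$ with at most $\gamma$ edges. The sample misses $B(S^*)$, and $B(S^*)$ contains every edge that is still violating. Finally, $3\gamma\ln n/(n\lambda)\le n^{1/(3\ell)-1/k}$.
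\end{proof}

\begin{lemma}\label{lem:few}
With high probability, $|\Viol(H)|=O(n^{1+1/k}\log^2n)$ in Step 3.
\end{lemma}

\begin{proof}
For $p=2$ we have $\ell\ge(k-1)/2$, so $(1-1/k)/\ell\le2/k$ and Lemma~\ref{lem:first} gives the bound. For $p>2$ we have $3\ell>k$, so the factor in Claim~\ref{clm:later} is below one. After Step 2, the exponent of $n$ in the second term of Lemma~\ref{lem:first} is at most
\[
1-\frac1k+\frac1\ell+(p-2)\Bigl(\frac1{3\ell}-\frac1k\Bigr)=1+\frac{p+1}{3\ell}-\frac{p-1}{k}\le1+\frac1k .\qedhere
\]
\end{proof}

\subsection{A Streaming Implementation of Algorithm~\ref{alg}}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We draw and store the sets $Z_j$ before reading the stream. Step 1 consists of $O(n\lambda)$ independent uses of Proposition~\ref{prop:prim}(i). None of them depends on the outcome of another, so they share the first pass.

In each later pass $H$ is in memory. When an update to $uv$ arrives, we test whether $\dist_H(u,v)>t$ and ignore the update if not. An iteration of Step 2 is then one pass with $n\lambda$ samplers. Step 3 is one pass of Proposition~\ref{prop:prim}(ii), with $K$ equal to the bound of Lemma~\ref{lem:few}.

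This makes $p$ passes and uses $\Ot(n^{1+1/k})$ space. The errors of all samplers add up to less than $1/n$.
\end{proof}

\section{The Lower Bound}

We now prove Result~\ref{res:lower}.

\begin{theorem}\label{thm:lower}
There is a constant $c>0$ such that the following holds for all $1\le t\le cn^{1/3}$. Consider a randomized linear sketch of size $s$ whose decoder, on every $n$-vertex graph and with probability at least $2/3$, outputs a $t$-spanner. Then
\[
s=\Omega\bigl(n^{3/2}/t^{5/2}\bigr),\qquad\text{and}\qquad s=\Omega\bigl(n^2/t^3\bigr)\ \text{ if the sketch is over }\F_2 .
\]
The same bounds hold if the decoder only outputs a $t$-approximation of the distance between two fixed vertices.
\end{theorem}

The proof has three steps.
\begin{enumerate}
\item[(i)] We express the visibility of a planted edge through a random character, which has small energy on the thick path (Claim~\ref{clm:spectral}).
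\item[(ii)] We show that every character has almost the same energy on two random halves of a star (Lemma~\ref{lem:slide}). This is the main step, and we prove it last.
\item[(iii)] We apply (ii) once for each pair of layers, to move a star from one end of the path to the other (Lemma~\ref{lem:hidden}).
\end{enumerate}

\subsection{Layered Graphs and Characters}

In this subsection and the next, $t$ is a positive integer with $8t\le n$, and $m=\lfloor n/(8t)\rfloor$.

\begin{distribution}\label{dist}\
\begin{enumerate}
\item[(i)] Choose disjoint vertex sets $X_0,Y_0,X_1,Y_1,\dots,X_t,Y_t$ of size $m$, and a further set $C$ of size $\lfloor n/2\rfloor$, uniformly at random. We call this choice the \emph{layout}.
\item[(ii)] Let $U$ contain all pairs between consecutive sets of the sequence $X_0,Y_0,\dots,X_t,Y_t$, and all pairs inside $C$.
\item[(iii)] Let $G_0$ contain each pair of $U$ independently with probability $1/2$.
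\item[(iv)] Choose $u\in X_0$, $v\in Y_t$ and $b\in\{0,1\}$ uniformly. The input is $G=G_0$ if $b=0$, and $G=G_0\cup\{uv\}$ if $b=1$.
\end{enumerate}
\end{distribution}

Note that $\dist_{G_0}(u,v)\ge2t+1$. The clique on $C$ only serves as a source of background edges.

Fix a deterministic sketch $\Phi$ of size $s$. For a set $F$ of pairs and a character $\theta$, define the \textbf{energy}, the \textbf{weight} and the \textbf{rank} by
\[
\En_F(\theta)=\sum_{f\in F}|1-\theta_f|^2,\qquad w_F(\theta)=e^{-\En_F(\theta)/4},\qquad R(F)=-\ln\int w_F(\theta)\,d\theta .
\]

\begin{claim}\label{clm:rank}
For every $F$, we have $0\le R(F)\le s$.
\end{claim}

\begin{proof}
The first inequality holds because $w_F\le1$. Let $\mu_F$ be the law of the sketch of a uniformly random subset of $F$. It is supported on at most $2^s$ values, and $\widehat{\mu_F}(\theta)=\prod_{f\in F}(1+\theta_f)/2$. Therefore
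\[
2^{-s}\le\sum_a\mu_F(a)^2=\int\prod_{f\in F}\Bigl(1-\frac{|1-\theta_f|^2}{4}\Bigr)d\theta\le\int w_F\,d\theta.\qedhere
\]
\end{proof}

Given the layout, let $\mu$ be the law of $\Phi(G_0)$, and write $\mu+a$ for its translate by $a$. Let $\nu$ be the measure on $\Theta$ with density $|\widehat{\sqrt\mu}|^2$. By Plancherel's identity, $\nu$ is a probability measure and, for every pair $f$,
\begin{equation}\label{eq:h}
h(f):=\Hel(\mu,\ \mu+a_f)=\int|1-\theta_f|^2\,d\nu(\theta).
\end{equation}
Both $\nu$ and $h$ depend only on the layout.

\begin{claim}\label{clm:spectral}
For every layout, $\sum_{f\in U}h(f)\le4s$. If the sketch is over $\F_2$, then $h(f)=0$ for all $f\in U$.
\end{claim}

\begin{proof}
Fix $f\in U$ and let $x_f$ indicate whether $f\in G_0$. Let $p$ and $q=p+a_f$ be the laws of $\Phi(G_0)$ given $x_f=0$ and $x_f=1$. Then $\mu=(p+q)/2$ and $\mu+a_f=(q+(q+a_f))/2$. Joint convexity and translation invariance give $h(f)\le\Hel(p,q)$. As in~\cite{BJKS04}, we bound this by information:
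\[
\Hel(p,q)\le2\Hel(p,\mu)+2\Hel(q,\mu)\le2D(p\|\mu)+2D(q\|\mu)=4\,I(x_f;\Phi(G_0)).
\]
The bits $x_f$ are independent, so these informations sum to at most $H(\Phi(G_0))\le s$.

Over $\F_2$, the law $\mu$ is uniform on the span of $\{a_f:f\in U\}$. Hence $\mu+a_f=\mu$ for $f\in U$.
\end{proof}

\subsection{Finishing the Proof of Theorem~\ref{thm:lower}}

The next lemma plays the role of the sampling lemma, and is proved in Section~\ref{sec:slide}. It holds for all characters at once. This matters because we apply it to a character that depends on the split.

\begin{lemma}[Sampling Lemma for Characters]\label{lem:slide}
Let $S$ be a set of $2m$ pairs, and let $B$ be a set of pairs disjoint from $S$. Split $S$ uniformly at random into sets $S',S''$ of size $m$, and put
\[
\Delta(\theta)=\max\Bigl\{0,\ \sqrt{\En_{S''}(\theta)}-\sqrt{\En_{S'}(\theta)}\Bigr\}.
\]
There is a function $\Lambda$ of the split, with $\E[\Lambda]\le1$, such that for every split and every $\theta\in\Theta$,
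\[
\Delta(\theta)^2\le32\Bigl(\Lambda+R(B\cup S)-R(B)+\tfrac14\En_B(\theta)\Bigr).
\]
\end{lemma}

\begin{lemma}\label{lem:hidden}
Under Distribution~\ref{dist},
\[
\E[h(uv)]=O\Bigl(\frac{t^3}{n}+\frac{s\,t^{5/2}}{n^{3/2}}\Bigr),\qquad\text{and}\qquad\E[h(uv)]=O\Bigl(\frac{t^3}{n}+\frac{s\,t^3}{n^2}\Bigr)\ \text{ over }\F_2 .
\]
\end{lemma}

\begin{proof}
Draw the layout and $u$, and then draw $\theta\sim\nu$ independently of $u$. Let $S_i=\{uy:y\in Y_i\}$ and
\[
\Delta_i=\max\Bigl\{0,\ \sqrt{\En_{S_i}(\theta)}-\sqrt{\En_{S_{i-1}}(\theta)}\Bigr\}.
\]
By telescoping and Cauchy--Schwarz, $\En_{S_t}(\theta)\le2\En_{S_0}(\theta)+2t\sum_{i=1}^t\Delta_i^2$. Since $v$ is uniform in $Y_t$, Equation~\eqref{eq:h} gives $\E[h(uv)]=\E[\En_{S_t}(\theta)]/m$. Since $u$ is uniform in $X_0$ and $S_0\subseteq U$, Claim~\ref{clm:spectral} gives $\E[\En_{S_0}(\theta)]\le4s/m$. Thus
\begin{equation}\label{eq:tele}
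\E[h(uv)]\le\frac{8s}{m^2}+\frac{2t}{m}\sum_{i=1}^t\E[\Delta_i^2].
\end{equation}

\paragraph{Choosing the backgrounds.} Let $1\le J\le m$ be an integer that we fix at the end. For $r=gJ+j$ with $0\le j<J$, let $\Gamma_r$ be the vertex-disjoint union of $g$ copies of $K_{J,2m}$ and one copy of $K_{j,2m}$. We ignore isolated vertices.

For each $1\le i\le t$, draw $r=gJ+j$ uniformly from $\{0,\dots,tJ-1\}$, and let $B_i\subseteq U$ consist of
\begin{itemize}
\item $g$ vertex-disjoint copies of $K_{J,2m}$ placed uniformly at random inside $C$, and
\item all pairs between $Y_{i-1}\cup Y_i$ and $j$ uniformly random vertices of $X_i$.
\end{itemize}
The copies fit in $C$ because they use at most $3tm\le3n/8$ vertices. Given the layout, these choices are independent of $u$ and $\theta$.

Put $S=S_{i-1}\cup S_i$. It is disjoint from $B_i$, because $u\in X_0$. The construction of $B_i$ uses $Y_{i-1}$ and $Y_i$ only through their union. So given $u$, this union and $B_i$, the pair $(S_{i-1},S_i)$ is a uniformly random split of $S$. Lemma~\ref{lem:slide} yields
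\begin{equation}\label{eq:step}
\E[\Delta_i^2]\le32\Bigl(1+\E[R(B_i\cup S)-R(B_i)]+\tfrac14\E[\En_{B_i}(\theta)]\Bigr).
\end{equation}

\paragraph{The rank term.} Let $\rho_r$ be the expected rank of a uniformly random copy of $\Gamma_r$ on the $n$ vertices. The whole experiment that produces $B_i$ and $S$ is invariant under permutations of the vertices. Hence, given $r$, the set $B_i$ is a uniformly random copy of $\Gamma_r$, and $B_i\cup S$ is a uniformly random copy of $\Gamma_{r+1}$. By Claim~\ref{clm:rank},
\[
\E[R(B_i\cup S)-R(B_i)]=\frac1{tJ}\sum_{r=0}^{tJ-1}(\rho_{r+1}-\rho_r)=\frac{\rho_{tJ}-\rho_0}{tJ}\le\frac{s}{tJ}.
\]

\paragraph{The energy term.} Fix the layout. A pair between $X_i$ and $Y_{i-1}\cup Y_i$ lies in $B_i$ with probability at most $J/m$, and it lies in no other background. A pair inside $C$ lies in each $B_i$ with probability at most $2tmJ/\binom{|C|}{2}\le3J/n$. Since $3tJ/n\le J/m$, every pair of $U$ lies in at most $J/m$ of the backgrounds in expectation. By~\eqref{eq:h} and Claim~\ref{clm:spectral},
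\[
\sum_{i=1}^t\E[\En_{B_i}(\theta)]\le\beta\cdot\frac{4sJ}{m},
\]
where $\beta=0$ for sketches over $\F_2$ and $\beta=1$ otherwise.

\paragraph{Choosing $J$.} Substituting both terms into~\eqref{eq:step} and then into~\eqref{eq:tele}, we get
\[
\E[h(uv)]\le\frac{8s}{m^2}+\frac{64t}{m}\Bigl(t+\frac sJ+\frac{\beta sJ}{m}\Bigr).
\]
Take $J=\lceil\sqrt m\,\rceil$ in general, and $J=m$ over $\F_2$. The lemma follows from $m=\Theta(n/t)$.
\end{proof}

\begin{lemma}\label{lem:bit}
Let $t\le c'n^{1/3}$ for a small constant $c'>0$. Suppose that, under Distribution~\ref{dist}, the bit $b$ can be guessed with probability at least $3/5$ from $\Phi(G)$, the layout, $u$ and $v$. Then $s$ satisfies the bounds of Theorem~\ref{thm:lower}.
\end{lemma}

\begin{proof}
Given the layout, $u$ and $v$, the value $\Phi(G)$ has law $\mu$ if $b=0$ and law $\mu+a_{uv}$ if $b=1$. So the guess is correct with probability at most
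\[
\tfrac12+\tfrac12\E\bigl[\sqrt{h(uv)}\bigr]\le\tfrac12+\tfrac12\sqrt{\E[h(uv)]}.
\]
Hence $\E[h(uv)]\ge1/25$. For small $c'$, the term $O(t^3/n)$ in Lemma~\ref{lem:hidden} is at most $1/50$. The other term is then at least $1/50$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
For spanners, round $t$ up to an integer and draw $G$ from Distribution~\ref{dist}. By averaging, we can fix the random choices of the sketch and keep success probability $2/3$. A $t$-spanner of $G$ contains $uv$ exactly when $b=1$, because $\dist_{G_0}(u,v)>t$. Now apply Lemma~\ref{lem:bit}.

For two fixed vertices $x$ and $y$, use Distribution~\ref{dist} on the other $n-2$ vertices, with $t'=\lceil2t\rceil$ in place of $t$. Let $G^+=G\cup\{xu,vy\}$. The distance from $x$ to $y$ in $G^+$ is $3$ if $b=1$, and at least $2t'+3>3t$ if $b=0$. So a $t$-approximation reveals $b$. Moreover, $\Phi(G^+)=\Phi(G)+a_{xu}+a_{vy}$ can be computed from $\Phi(G)$, $u$ and $v$. We fix the random choices as before and apply Lemma~\ref{lem:bit} to the sketch restricted to the $n-2$ vertices.
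\end{proof}

\subsection{Proof of the Sampling Lemma for Characters}\label{sec:slide}

We first treat a single character.

\begin{claim}\label{clm:one}
For every fixed $\phi\in\Theta$, we have $\E[e^{\Delta(\phi)^2/16}]\le2$ over the random split.
\end{claim}

\begin{proof}
We may assume that $\En_S(\phi)>0$. Generate the split by matching the elements of $S$ at random and then sending a random element of each matched couple to $S''$. Condition on the matching, and let $z_f=|1-\phi_f|^2\in[0,4]$. Then
\[
\En_{S''}(\phi)-\En_{S'}(\phi)=\sum_{\{f,f'\}}\pm(z_f-z_{f'})
\]
with independent uniform signs, and $\sum_{\{f,f'\}}(z_f-z_{f'})^2\le\sum_fz_f^2\le4\En_S(\phi)$.

We have $\sqrt{\En_{S''}}+\sqrt{\En_{S'}}\ge\sqrt{\En_S}$. So for $x>0$, the event $\Delta(\phi)\ge x$ implies that the signed sum is at least $x\sqrt{\En_S(\phi)}$. By Hoeffding's inequality, this has probability at most $e^{-x^2/8}$. Hence $\E[e^{\Delta(\phi)^2/16}]\le1+\int_1^\infty y^{-2}\,dy=2$.
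\end{proof}

Next we show that shifting by a character loses at most its weight. The symmetrization is in the spirit of Ginibre's correlation inequality~\cite{Gin70}.

\begin{claim}\label{clm:shift}
For every $\theta\in\Theta$, we have $\int w_B(\theta\phi)\,w_S(\phi)\,d\phi\ge w_B(\theta)\,e^{-R(B\cup S)}$.
\end{claim}

\begin{proof}
Write $\theta_f=e^{i\alpha}$ and $\phi_f=e^{i\alpha'}$. Since $(1-\cos\alpha)(1-\cos\alpha')\ge0$,
\[
\tfrac12\bigl(|1-\theta_f\phi_f|^2+|1-\theta_f\bar\phi_f|^2\bigr)=2-2\cos\alpha\cos\alpha'\le|1-\theta_f|^2+|1-\phi_f|^2 .
\]
Sum this over $f\in B$ and use the AM--GM inequality to get
\[
\tfrac12\bigl(w_B(\theta\phi)+w_B(\theta\bar\phi)\bigr)\ge w_B(\theta)\,w_B(\phi).
\]
Multiply by $w_S(\phi)$ and integrate. Both Haar measure and $w_S$ are invariant under $\phi\mapsto\bar\phi$, so the two terms on the left have the same integral. On the right, $w_Bw_S=w_{B\cup S}$ because $B$ and $S$ are disjoint.
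\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:slide}]
Define $\Lambda$ by
\[
e^{\Lambda}=e^{R(B)}\int w_B(\phi)\,e^{\Delta(\phi)^2/16}\,d\phi .
\]
The probability density $e^{R(B)}w_B$ does not depend on the split. So Claim~\ref{clm:one} gives $\E[e^\Lambda]\le2$, and Jensen's inequality gives $\E[\Lambda]\le\ln2\le1$.

Now fix the split and a character $\theta$. For any $\phi$ and $f$, the numbers $|1-\theta_f\phi_f|$ and $|1-\theta_f|$ differ by at most $|1-\phi_f|$. The triangle inequality in $\ell_2$ gives
\[
\Delta(\theta)\le\Delta(\theta\phi)+\sqrt{\En_{S'}(\phi)}+\sqrt{\En_{S''}(\phi)}\le\Delta(\theta\phi)+\sqrt{2\En_S(\phi)} .
\]
Thus $\Delta(\theta)^2\le2\Delta(\theta\phi)^2+4\En_S(\phi)$, which implies
\[
e^{\Delta(\theta\phi)^2/16}\ge e^{\Delta(\theta)^2/32}\,w_S(\phi).
\]
By the translation invariance of Haar measure and Claim~\ref{clm:shift},
\[
e^{\Lambda-R(B)}=\int w_B(\theta\phi)\,e^{\Delta(\theta\phi)^2/16}\,d\phi\ \ge\ e^{\Delta(\theta)^2/32}\,w_B(\theta)\,e^{-R(B\cup S)} .
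\]
Taking logarithms completes the proof.
\end{proof}

\appendix

\section{Further Extensions}\label{app:ext}

\subsection{Extending Theorem~\ref{thm:upper} to Weighted Graphs}

Suppose that edge weights lie in $[1,W]$ and that each update carries the weight of its edge. For $\varepsilon\in(0,1)$, group the weights by powers of $1+\varepsilon$, and run Algorithm~\ref{alg} on all groups in parallel. The endpoints of every edge are then joined by at most $6\ell-1$ output edges from its own group. So the stretch grows by a factor $1+\varepsilon$, and the number of passes is unchanged. The space, and the bound on the failure probability, are multiplied by the number $O(1+\varepsilon^{-1}\log W)$ of groups.

\subsection{Extending Theorem~\ref{thm:lower} to All Algorithms for XOR Streams}

In an \emph{XOR stream}, each update names a pair of vertices and toggles the presence of that edge. Theorem~\ref{thm:upper} holds in this model too. Indeed, the sampler of~\cite{JST11} is built from subsampling and sparse recovery, and sparse recovery can be done over $\F_2$ with BCH syndromes. Here the one-pass lower bound needs no linearity assumption.

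\begin{theorem}
Let $1\le t\le cn^{1/3}$. Every one-pass algorithm that computes a $t$-spanner with probability at least $2/3$ on XOR streams of length $O(n^4)$ uses $\Omega(n^2/t^3)$ bits of memory.
\end{theorem}

\begin{proof}
We use the linearization argument of Hosseini, Lovett and Yaroslavtsev~\cite{HLY19}, and include it because we need it for an input distribution. It rests on Chang's inequality~\cite{IMR14}: if $z$ is uniform on a subset of $\F_2^N$ of density $\alpha$, and $\chi_1,\dots,\chi_d$ are characters indexed by linearly independent vectors, then $\sum_l(\E\chi_l(z))^2\le2\ln(1/\alpha)$.

Let the algorithm use $M$ bits, and put $N=\binom n2$ and $K=2N$. Draw $G$ from Distribution~\ref{dist}, and draw $z_1,\dots,z_K\in\F_2^N$ uniformly and independently. Present $z_1,\dots,z_K$ to the algorithm, followed by $G+\zeta$, where $\zeta=\sum_jz_j$. The resulting graph is $G$. Fix the coins of the algorithm so that its output reveals $b$ with probability at least $2/3$.

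Consider the sequence of memory states after $z_1,\dots,z_K$. It is independent of $G$. The sequences of probability below $2^{-(M+1)K}$ have total probability at most $2^{-K}$. So some sequence has probability at least $2^{-(M+1)K}$ and conditional success probability at least $2/3-2^{-K}$. Condition on it. The $z_j$ are now independent and uniform on sets whose densities satisfy $\prod_j\alpha_j\ge2^{-(M+1)K}$. The output is a fixed function of $G+\zeta$.

Call a character $\chi$ \emph{large} if $\frac1K\sum_j(\E\chi(z_j))^2\ge\frac12$. Averaging Chang's inequality over $j$ shows that the large characters span a space $L$ of dimension at most $4(M+1)$. For $\chi\notin L$, the AM--GM inequality gives $(\E\chi(\zeta))^2\le2^{-K}$.

Let $y$ be uniform in $L^\perp$. The Fourier coefficients of $\zeta+y$ equal those of $\zeta$ on $L$, and vanish elsewhere. By Plancherel and Cauchy--Schwarz, $\zeta$ and $\zeta+y$ are within total variation distance $2^{(N-K)/2}=o(1)$. Finally, $G+\zeta+y$ can be sampled given only $G$ modulo $L^\perp$, which is a linear sketch over $\F_2$ of size at most $4(M+1)$. This sketch reveals $b$ with probability $2/3-o(1)\ge3/5$, so Lemma~\ref{lem:bit} gives $M=\Omega(n^2/t^3)$.
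\end{proof}

\end{document}
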